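\documentclass[11pt]{amsart}

\usepackage{amssymb, mathtools}
\usepackage[vmargin=1in, hmargin=1.25in]{geometry}
\usepackage{microtype}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{stepx}{Step}
\newenvironment{step}[1]{\renewcommand\thestepx{#1}\stepx}{\endstepx}

\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\End}{End}
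\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\HH}{H}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\A{\mathbb{A}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cU{\mathcal{U}}
\newcommand\tG{\widetilde{G}}
\newcommand\hH{\widehat{H}}

\title{The stable arithmeticity of thin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the copies of a Zariski dense subgroup of a classical arithmetic group, placed in all
coordinate blocks of large enough matrices, generate a subgroup of finite index.  The proof uses no
unipotent elements and applies to cocompact lattices.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}
\label{section:introduction}

Let $H$ be a Zariski dense subgroup of an arithmetic group such as $\SL_d(\Z)$.  The group $H$ is
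{\em arithmetic} if it has finite index and {\em thin} otherwise.  Thin groups are common.  Groups
with random generators are thin \cite{Aoun, FuchsRivin}, and so are some classical monodromy groups
\cite{BravThomas}.  Deciding whether a given group is thin is a basic open problem; see
\cite{KLLR, Sarnak}.  It is especially hard inside a cocompact lattice, since the standard
criteria for arithmeticity start from unipotent elements.  In this paper, we solve this problem for
the groups that are obtained from a fixed group by stabilization.

\subsection{Stabilization}
For a $d \times d$ matrix $h$ and an injection $I\colon \{1,\ldots,d\} \rightarrow \{1,\ldots,N\}$, let
$h_I$ be the $N \times N$ matrix that acts as $h$ on the coordinates $I(1),\ldots,I(d)$ and as the
identity on the others.  For a group $H$ of $d \times d$ matrices, define
\[H[N] = \langle h_I \mid \text{$h \in H$ and $I\colon \{1,\ldots,d\} \hookrightarrow \{1,\ldots,N\}$} \rangle.\]
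For instance, if $H = \SL_2(\Z)$ then $H[N] = \SL_N(\Z)$.  The groups $H[N]$ form the smallest sequence
that contains $H$ and is closed under adding and permuting coordinates.  For symplectic groups we make
the same definition with each coordinate replaced by a hyperbolic plane.

\begin{question}
\label{question:main}
Let $H$ be Zariski dense.  Can the groups $H[N]$ all be thin?
\end{question}

One might expect them to be thin when $H$ is a free group whose generators have enormous entries.  In
that case the only evident relations between different copies of $H$ say that copies with disjoint
supports commute.

\subsection{Main theorem}
Our main theorem says that the answer to Question \ref{question:main} is no.  We first state it in two
familiar cases.

\begin{maintheorem}
\label{maintheorem:split}
Let $d \geq 2$ and let $H$ be a Zariski dense subgroup of $\SL_d(\Z)$ (resp.\ $\Sp_{2d}(\Z)$).  Then
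for all sufficiently large $N$, the group $H[N]$ has finite index in $\SL_N(\Z)$ (resp.\ $\Sp_{2N}(\Z)$).
\end{maintheorem}

Permutation matrices normalize $H[N]$, but we do not add them to it.  In particular, $H$ is allowed to
lie in an arbitrarily deep congruence subgroup.

\subsection{Classical groups}
\label{section:classical}
The general statement covers all classical types.  Fix the following data:
\begin{itemize}
\item A number field $F$ and a finite set $S$ of places of $F$ containing the archimedean ones.  Let
$\cO_S$ be the ring of $S$-integers.
\item A central simple $F$-algebra with involution $(B,\ast)$ in the sense of \cite{KMRT}.  Thus the center $Z$
of $B$ is either $F$ or a quadratic \'{e}tale $F$-algebra on which $\ast$ acts
nontrivially.\footnote{We allow $Z = F \times F$, in which case $B = B_0 \times B_0^{\mathrm{op}}$ and $\ast$
exchanges the factors.}
\item An $\cO_S$-order $\cO \subset B$ with $\cO^{\ast} = \cO$.
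\end{itemize}
For a matrix $g$ over $B$, write $g^{\ast}$ for its conjugate transpose.  Let $G_n$ be the connected
algebraic group over $F$ with
\[G_n(F) = \{g \in \Mat_n(B) \mid \text{$g^{\ast} g = 1$ and $\Nrd(g) = 1$}\},\]
and let $G_n(\cO) = G_n(F) \cap \Mat_n(\cO)$.  Here are some examples:

\medskip
\begin{center}
\begin{tabular}{l|l|l}
$B$ & involution & $G_n$ \\
\hline
$F \times F$ & exchange & $\SL_n$ \\
$\Mat_2(F)$ & adjugate & $\Sp_{2n}$ \\
$\End(W)$ with $W$ a quadratic space & adjoint & $\SO(W^{\oplus n})$ \\
$\End(W)$ with $W$ a hermitian space & adjoint & $\SU(W^{\oplus n})$
\end{tabular}
\end{center}
\medskip

\noindent
We call a subgroup of $G_d(F)$ {\em Zariski dense} if it is Zariski dense in $\Res_{F/\Q} G_d$.  Theorem
\ref{maintheorem:split} is the special case of the following theorem given by the first two rows of the table
with $F = \Q$ and $S = \{\infty\}$.

\begin{maintheorem}
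\label{maintheorem:general}
Let $d \geq 2$ and let $H$ be a Zariski dense subgroup of $G_d(\cO)$.  Assume that $H$ is unbounded in
$G_d(F_v)$ for each finite place $v \in S$.  Then for all sufficiently large $N$, the group $H[N]$ has
finite index in $G_N(\cO)$.
\end{maintheorem}

\begin{example}
Let $F = \Q(\sqrt{2})$, let $B = \Q(\sqrt[4]{2})$ with its nontrivial automorphism over $F$, and let $S$
consist of the two real places of $F$.  At these places $G_N$ is $\SL_N(\R)$ and $\SU(N)$.  For
every Zariski dense $H < G_2(\cO)$, the group $H[N]$ is therefore a cocompact lattice in $\SL_N(\R)$
once $N$ is large.
\end{example}

\begin{example}
Let $(a,b,c)$ be a primitive Pythagorean triple of positive integers and let $\theta$ be the angle with
$\cos \theta = a/c$ and $\sin \theta = b/c$.  Rotations by $\theta$ about two perpendicular axes in $\R^3$
generate a free group \cite{Swierczkowski}.  Rotation of the plane by $\theta$ has infinite order and
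generates a group that is unbounded at each prime dividing $c$.  Theorem \ref{maintheorem:general} with
$B = \Q$ thus says that for $N$ large, the rotations by $\theta$ in the coordinate planes of $\R^N$ generate
a finite-index subgroup of $\SO_N(\Z[1/c])$.
\end{example}

\subsection{Homology}
Theorem \ref{maintheorem:general} implies that for $N$ large, $H[N]$ is finitely presented and has
Kazhdan's property (T).  It also determines its stable rational homology.  For instance, Borel
\cite{Borel} proved that all finite-index subgroups of $\SL_N(\Z)$ have the same rational homology in a
range of degrees that grows with $N$, and similarly for $\Sp_{2N}(\Z)$.  We deduce the following.

\begin{maincorollary}
Let $d \geq 2$ and $k \geq 0$, and let $H$ be a Zariski dense subgroup of $\SL_d(\Z)$.  Then the map
$\HH_k(H[N];\Q) \rightarrow \HH_k(\SL_N(\Z);\Q)$ is an isomorphism for all sufficiently large $N$.  The same
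holds for symplectic groups.
\end{maincorollary}

\subsection{Prior work}
Tits \cite{Tits} proved that in a Chevalley group of rank at least $2$, the $m$th powers of the
elementary matrices generate a subgroup of finite index.  This gives Theorem \ref{maintheorem:split} when $H$
is itself arithmetic.  Venkataramana \cite{VenkataramanaDense}, Oh \cite{Oh}, and Benoist--Miquel
\cite{BenoistMiquel} proved much more general criteria.  All of them require a supply of unipotent
elements, and $G_N(\cO)$ has no nontrivial ones when it is cocompact.

Several particular families of groups are known to be arithmetic once they are large enough.  These include
the monodromy groups of vanishing lattices studied by Janssen \cite{Janssen} and Ebeling \cite{Ebeling}, and the images
of the Burau representations at a fixed root of unity studied by Venkataramana \cite{VenkataramanaBurau}.
For definite forms, Giles--Selinger \cite{GilesSelinger} and Amy--Glaudell--Ross \cite{AGR} showed that certain
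explicit small matrices, placed in all coordinate blocks, generate the unitary groups over rings like
$\Z[1/\sqrt{2},i]$.  These proofs use the special form of the generators.  For an arbitrary nontrivial
$2 \times 2$ unitary matrix, Bouland--Aaronson \cite{BoulandAaronson} proved a density theorem for the group
generated by its copies.  We have not seen Question \ref{question:main} stated in this generality, and we know of no
earlier result that answers it for all Zariski dense subgroups of even one group $\SL_d(\Z)$.

\subsection{Necessity of hypotheses}
The hypotheses of Theorem \ref{maintheorem:general} cannot simply be dropped:
\begin{itemize}
\item If $d=1$, then $H[N] = H^N$ consists of diagonal matrices.
\item If $H$ is only Zariski dense in $G_d$ over $F$, then $H[N]$ might be defined over a subfield.  An example is
$\SL_2(\Z) < \SL_2(\Z[i])$.
\item If the entries of $H$ are integral at a finite place $v \in S$, then so are those of $H[N]$.
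\end{itemize}
The bound on $N$ in our proof depends on $H$.  We do not know whether it has to, and our theorem does not decide
whether $H[N]$ is thin for a given small $N$.

\subsection{Sketch of proof}
Let $H[\infty]$ be the union of the $H[N]$.  It contains many conjugates of $H$, each supported on the image
of an isometric embedding $u$ of $B^d$.  Call these embeddings {\em good frames}.  The proof has three parts.

First, we show that the inner products between finitely many good frames can be prescribed exactly, provided
that they are divisible by a fixed integer and are small at the places where $G_N$ is compact.  Each of these inner
products is a sum over many coordinates, and we arrange this sum as a digit expansion.  This is where we
need $N$ to be large.

Second, we use this freedom to create relations.  For each $g$ in a nonempty adelically open set, we write down
inner products between seven frames that force an explicit word in the corresponding conjugates of $H$ to
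carry the first frame $u$ to $ug$.  It follows that for all $g$ in an arithmetic subgroup $\Delta$ of $G_d(F)$, the
group $H[\infty]$ contains a block matrix $g \oplus g'$.  We have no control over $g'$.

Third, we cancel $g'$ using the fact that matrices with disjoint supports commute.  This shows that
$H[N]$ contains the commutator subgroup of $\Delta[N]$.  Strong approximation shows that $\Delta[N]$ has finite
index, and property (T) then shows that its commutator subgroup does too.

\subsection{Outline of paper}
We recall what we need about classical groups in \S \ref{section:background}, and in \S \ref{section:generation}
we prove that $\Delta[N]$ has finite index.  The first two parts of the above sketch are in
\S \ref{section:products} and \S \ref{section:loops}.  We prove Theorem \ref{maintheorem:general} in
\S \ref{section:proof}.

\section{Basic properties of classical groups}
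\label{section:background}

Fix the data $(F,S,B,\ast,\cO)$ from \S \ref{section:classical}.  An integer will be called {\em large} if it
exceeds a constant that depends only on these data.  Our references are \cite{PR} for arithmetic groups and
\cite{KMRT, Scharlau} for hermitian forms.

\subsection{Compact and noncompact places}
Let $T$ be the set of $v \in S$ such that $G_n(F_v)$ is noncompact for some $n$, and let $D = S \setminus T$.  Every
place in $D$ is real.  Since $G_{kn}$ contains $(G_n)^k$, for $v \in T$ the $F_v$-rank of $G_n$ tends to infinity
with $n$.

\begin{lemma}
\label{lemma:enlarge}
Let $H$ be as in Theorem \ref{maintheorem:general}.  Then $T \neq \emptyset$.  For all $n \geq d$ the group $H[n]$
is Zariski dense, and if $n$ is also large then $H[n]$ is unbounded in $G_n(F_v)$ for all $v \in T$.
\end{lemma}
\begin{proof}
The Lie algebra of $G_n$ consists of the matrices $X$ with $X^{\ast} = -X$ and $\Trd(X) = 0$.  It is spanned by
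such matrices that are supported on two coordinates.  The Zariski closure of $H[n]$ contains every coordinate copy of
$\Res_{F/\Q} G_d$, so it is all of $\Res_{F/\Q} G_n$.  In particular, for $n$ large $H[n]$ is infinite.  Since it is discrete in
$\prod_{v \in S} G_n(F_v)$, we have $T \neq \emptyset$.  Unboundedness at finite places of $S$ holds by assumption.
At archimedean places of $T$ it follows from Zariski density, since compact subgroups of real algebraic groups are
algebraic.
\end{proof}

Since $(H[n])[N] = H[N]$, this lets us increase $d$.  We assume from now on that $T \neq \emptyset$.  For $n$ large,
$G_n$ is absolutely almost simple and $G_n(\cO)$ is a lattice in a product of groups that are compact or have rank at least
$2$.  It therefore has property (T); see \cite[Chapter III]{Margulis}.  In particular:

\begin{theorem}[Kazhdan]
\label{theorem:kazhdan}
For $n$ large, every finite-index subgroup of $G_n(\cO)$ is finitely generated and has finite abelianization.
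\end{theorem}

\subsection{Adeles}
Let $\A^S$ and $\A^T$ be the adeles of $F$ with the places in $S$ (resp.\ $T$) omitted, so
$\A^T = \A^S \times \prod_{v \in D} F_v$.  For an affine $F$-variety $Y$, the {\em adelic topology} on $Y(F)$ will mean
the one induced from $Y(\A^T)$.  For instance, a basis of neighborhoods of $0$ in $B$ is given by the sets
\[\{\alpha \in m\cO \mid \text{$\|\alpha\|_v < \epsilon$ for all $v \in D$}\} \quad \text{with $m \geq 1$ and $\epsilon > 0$}.\]
Invertible $F$-linear maps are homeomorphisms for this topology.  Since $T \neq \emptyset$, the field $F$ is dense in $\A^T$.

Let $\tG_n \rightarrow G_n$ be the simply connected cover.  It is an isomorphism unless $G_n$ is of orthogonal type, in
which case it has degree $2$.  In all cases, the square of an element of $G_n(F)$ lifts to $\tG_n(F)$.  We let $\tG_n$
act on $B^n$ through $G_n$.  A {\em congruence subgroup} of $\tG_n(F)$ is its intersection with a compact open subgroup of
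$\tG_n(\A^S)$.  The image of a congruence subgroup in $G_n(F)$ is commensurable with $G_n(\cO)$; see \cite[\S 5.4]{PR}.

\subsection{Strong approximation}
We will use the following standard theorem.

\begin{theorem}
\label{theorem:approximation}
Let $G$ be a simply connected absolutely almost simple $F$-group such that $G(F_v)$ is noncompact for some $v \in T$.
\begin{itemize}
\item[(i)] The group $G(F)$ is dense in $G(\A^T)$, and thus in $G(\A^S)$.
\item[(ii)] Let $Y$ be a homogeneous space of $G$ whose geometric stabilizers are connected, semisimple, and simply
connected (possibly trivial).  If $Y(F_v) \neq \emptyset$ for all places $v$, then $Y(F)$ is dense in $Y(\A^S)$.
\end{itemize}
\end{theorem}

Part (i) is the theorem of Kneser and Platonov \cite[Theorem 7.12]{PR}.  In (ii), the Hasse principle of Borovoi
\cite[\S 7]{Borovoi} gives a point of $Y(F)$.  Its stabilizer has trivial $\HH^1$ at all finite places
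\cite[Theorem 6.4]{PR}.  Together with Lang's theorem, this implies that $G(\A^S)$ acts transitively on $Y(\A^S)$, so (ii)
follows from (i).

\section{Generating congruence subgroups}
\label{section:generation}

This section proves the following proposition.  Our method is to move one vector to another through a vector orthogonal to
both.  Arguments of this kind go back to Kneser \cite{Kneser}.

\begin{proposition}
\label{proposition:generation}
Let $d$ be large and let $\Delta < G_d(\cO)$ be the image of a congruence subgroup of $\tG_d(F)$.  Then $\Delta[N]$ has finite
index in $G_N(\cO)$ for all $N \geq d$.
\end{proposition}

\subsection{Unit vectors}
Regard $B^n$ as a right $B$-module of column vectors with basis $e_1,\ldots,e_n$.  Let $X_n$ be the $F$-variety of
$x \in B^n$ with $x^{\ast} x = 1$.  We call its points {\em unit vectors}, and we say that $x$ and $y$ are {\em orthogonal} if
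$x^{\ast} y = 0$.  For $n$ large, $X_n$ is a homogeneous space of $\tG_n$, and the stabilizer of $e_i$ is a copy of
$\tG_{n-1}$.

\begin{lemma}
\label{lemma:transitive}
Let $n$ be large and let $U < \tG_n(\A^S)$ be a compact open subgroup.  Then $U e_1$ is open in $X_n(\A^S)$, and
$X_n(F) \cap U e_1 = (\tG_n(F) \cap U) e_1$.
\end{lemma}
\begin{proof}
The orbit map is smooth with connected fibers.  It is therefore open at each place, and by Lang's theorem and Hensel's
lemma it is surjective on integral points at almost all places.  This gives the first assertion.

For the second, consider $x \in X_n(F) \cap U e_1$.  The variety $Y = \{g \in \tG_n \mid g e_1 = x\}$ is a torsor under
$\tG_{n-1}$.  It has points at all finite places by \cite[Theorem 6.4]{PR}, and it also has complex points.  At a real place $v$,
Witt's theorem says that the full unitary group acts transitively on $X_n(F_v)$.  The stabilizer meets all components of that group,
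so $X_n(F_v)$ is connected.  Since the $\tG_n(F_v)$-orbits are open, there is only one of them, and $Y(F_v) \neq \emptyset$.  Theorem
\ref{theorem:approximation} now gives a point of $Y(F)$ in the nonempty open set $Y(\A^S) \cap U$.
\end{proof}

\subsection{Common orthogonal vectors}
Call a pair $(x,y)$ of unit vectors {\em nondegenerate} if $1 - t^{\ast} t$ is invertible, where $t = x^{\ast} y$.  The span of
$x$ and $y$ is then a nondegenerate free module of rank $2$, so its orthogonal complement $\langle x,y \rangle^{\perp}$ is
also nondegenerate.

\begin{lemma}
\label{lemma:local}
There is a finite set $\Sigma_0$ of places outside $S$ such that the following hold for $n$ large.
\begin{itemize}
\item[(i)] If $v \notin S \cup \Sigma_0$, then any two unit vectors in $\cO_v^n$ are orthogonal to a common unit vector in $\cO_v^n$.
\item[(ii)] If $v \in S$ and $(x,y)$ is a nondegenerate pair in $X_n(F_v)$, then $\langle x,y \rangle^{\perp}$ contains a unit
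vector.  If $v \in T$, then the special unitary group of $\langle x,y \rangle^{\perp}$ is noncompact.
\end{itemize}
\end{lemma}
\begin{proof}
For almost all $v$, the residue characteristic is odd, the center of $\cO_v$ is unramified, and $\cO_v = \End(W)$ for a
lattice $W$ with a unimodular symmetric, alternating, or hermitian form that induces $\ast$.  Let $r$ be the rank of $W$.  A unit
vector in $\cO_v^n$ is an isometric embedding $W \rightarrow W^{\oplus n}$.  The orthogonal complement of two of these is a
direct summand of corank at most $2r$.  The radical of its reduction thus has rank at most $2r$, so it contains a unimodular
sublattice of rank at least $(n-4)r$.  Unimodular lattices are determined by their reductions, and over a finite field a
nondegenerate form represents all nondegenerate forms of the same type and smaller rank.  This proves (i) for $n \geq 6$.

For (ii), if $Z$ splits at $v$ then all nondegenerate forms of a given rank are isometric and the assertion is clear.  Otherwise,
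write $B_v = \End(W)$ for a hermitian or skew-hermitian space $W$ over a division algebra.  Then $\langle x,y \rangle^{\perp}$
corresponds to a nondegenerate subspace $W'$ of $W^{\oplus n}$ of codimension $2 \dim W$.  If $v \in D$, then $W$ and $W'$ are
definite of the same sign, so $W$ embeds in $W'$.  If $v \in T$, then the Witt index of $W'$ tends to infinity with $n$.  For $n$
large, $W'$ therefore has a noncompact special unitary group and contains the hyperbolic space $W \oplus (-W)$.
\end{proof}

\subsection{Two stabilizers}
Proposition \ref{proposition:generation} follows by induction on $N$ from the next lemma, which shows that $\Delta[N]$ contains
the image of a congruence subgroup of $\tG_N(F)$.

\begin{lemma}
Let $n$ be large and let $G'$ and $G''$ be the stabilizers of $e_1$ and $e_2$ in $\tG_n$.  Let $U < \tG_n(\A^S)$ be a compact open
subgroup.  Then the group $\Lambda$ generated by $G'(F) \cap U$ and $G''(F) \cap U$ contains a congruence subgroup of $\tG_n(F)$.
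\end{lemma}
\begin{proof}
Let $X'$ and $X''$ be the varieties of unit vectors orthogonal to $e_1$ and $e_2$, respectively.  Lemma \ref{lemma:transitive}
applies to the actions of $G'$ on $X'$ and of $G''$ on $X''$.  The group $G''(F) \cap U$ is Zariski dense in $G''$, so it contains
an element $g_0$ such that $y_0 = g_0 e_1$ forms a nondegenerate pair with $e_1$.  Choose a compact open subgroup $U_1 < U$ with
\begin{equation}
\label{eqn:uone}
U_1 y_0 \cap X''(\A^S) \subset (G''(\A^S) \cap U) e_1.
\end{equation}
This is possible since the right-hand side is a neighborhood of $y_0$ in $X''(\A^S)$.

The set $\Omega = (G'(\A^S) \cap U_1) e_2$ is open in $X'(\A^S)$.  We can therefore find a nonempty finite set
$\Sigma \supset \Sigma_0$ of places outside $S$ such that $\Omega$ contains every point of $X'(\A^S)$ that is integral outside
$\Sigma$ and close enough to $e_2$ at $\Sigma$.  Enlarging $\Sigma$, we can assume that all points of $U_1 y_0$ are integral outside
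$\Sigma$.

Let $U_2 < U_1$ be a small compact open subgroup.  Consider $g \in \tG_n(F) \cap U_2 g_0$ and set $y = g e_1$.  If $U_2$ is small enough,
then the pair $(e_1,y)$ is nondegenerate.  Let $Y$ be the variety of unit vectors in $\langle e_1,y \rangle^{\perp}$.  For
$v \in \Sigma$, the orthogonal projection $z$ of $e_2$ to $\langle e_1,y \rangle^{\perp}$ is $v$-adically close to $e_2$, so
$z (z^{\ast} z)^{-1/2}$ is a point of $Y(F_v)$ close to $e_2$.  Together with Lemma \ref{lemma:local}, this shows that for $U_2$ small
enough $Y$ has points at all places and $Y(\A^S)$ meets $\Omega$.

The variety $Y$ is a form of $X_{n-2}$.  It is homogeneous under the simply connected cover of the special unitary group of
$\langle e_1,y \rangle^{\perp}$, with geometric stabilizer $\tG_{n-3}$.  Theorem \ref{theorem:approximation} thus gives some
$x \in Y(F) \cap \Omega$.  By Lemma \ref{lemma:transitive}, we have $x = g' e_2$ with $g' \in G'(F) \cap U_1$.  Since $y$ is orthogonal to
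$x$, the vector $(g')^{-1} y$ lies in $X''(F) \cap U_1 y_0$.  By \eqref{eqn:uone} and Lemma \ref{lemma:transitive}, it equals $g'' e_1$
with $g'' \in G''(F) \cap U$.  Then $(g' g'')^{-1} g \in G'(F) \cap U$, so $g \in \Lambda$.  Since $g_0 \in \Lambda$, we conclude that
$\Lambda$ contains $\tG_n(F) \cap U_2$.
\end{proof}

\section{Prescribing inner products}
\label{section:products}

For the rest of the paper, fix $H < G_d(\cO)$ as in Theorem \ref{maintheorem:general}.  Using Lemma \ref{lemma:enlarge}, we assume that
$d$ is large and even and that $H$ is unbounded at all places in $T$.

\subsection{Good frames}
Let $B^{\infty}$ be the module of finitely supported column vectors.  Let $H[\infty] = \bigcup_N H[N]$, and let $\hH$ be the group generated
by $H[\infty]$ and the finitely supported permutation matrices.  The group $H[\infty]$ is normal in $\hH$.

A {\em frame} is a $d$-tuple $u$ of vectors in $B^{\infty}$, regarded as a matrix with $d$ columns, such that $u^{\ast} u = 1$.  The
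{\em standard frame} is $u_0 = (e_1,\ldots,e_d)$.  A frame is {\em good} if it lies in $\hH u_0$, and a vector is {\em good} if it lies in
$\hH e_1$.  The goal of this section is the following.

\begin{proposition}
\label{proposition:gram}
For all $m \geq 2$, there is a neighborhood $\cU$ of $0$ in $\Mat_d(B)$ for the adelic topology with the following property.  For all choices of
$A_{ij} \in \cU$ for $1 \leq i < j \leq m$, there exist good frames $u_1,\ldots,u_m$ with $u_i^{\ast} u_j = A_{ij}$ for all $i<j$.
\end{proposition}

\subsection{Substitution}
Permuting the coordinates of a good vector gives a good vector.  The next lemma gives another way to build them.

\begin{lemma}
\label{lemma:substitute}
The following hold.
\begin{itemize}
\item[(i)] Let $p$ and $p'$ be good vectors and let $t$ be an entry of $p$.  Delete this entry and insert a copy of $p' t$ in unused
coordinates.  Then the result is good.
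\item[(ii)] If $p_1,\ldots,p_d$ are good vectors with disjoint supports, then $(p_1,\ldots,p_d)$ is a good frame.
\end{itemize}
\end{lemma}
\begin{proof}
Write $p' = \gamma e_1$ with $\gamma \in \hH$ supported on the first $k$ coordinates.  Let $I$ be an injection taking $1$ to the position of $t$
and taking $2,\ldots,k$ to other coordinates where $p$ vanishes.  Then $\gamma_I \in \hH$, and up to a permutation $\gamma_I p$ is the vector described in (i).
For (ii), apply this construction to the columns of $u_0$ one at a time, each time using coordinates where all the columns vanish.  Then permute
the coordinates.
\end{proof}

Define
\[\cP = \{p^{\ast} p' \mid \text{$p$ and $p'$ are good vectors}\} \subset \cO.\]
This set contains $0$ and $1$.  The following lemma lets us form weighted sums in it.  It is similar in spirit to the linear combinations of unitaries used in
quantum computing \cite{ChildsWiebe}.

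\begin{lemma}
\label{lemma:weighted}
Let $s_1,\ldots,s_q$ be entries in distinct positions of one good vector, and let $t_1,\ldots,t_q$ be entries in distinct positions of a second (possibly equal) good vector.  Then
$\sum_i s_i^{\ast} \alpha_i t_i \in \cP$ for all $\alpha_1,\ldots,\alpha_q \in \cP$.
\end{lemma}
\begin{proof}
Write $\alpha_i = p_i^{\ast} p'_i$.  Substitute $p_i s_i$ for $s_i$ in the first vector and $p'_i t_i$ for $t_i$ in the second.  Permute the coordinates
of the two results separately so that for each $i$, the vectors $p_i s_i$ and $p'_i t_i$ occupy a common set of coordinates in their original relative position, and so that
there are no other overlaps.  The inner product is then the indicated sum.
\end{proof}

\subsection{Monomials}
A {\em monomial} is a product of entries of elements of $H$.  Since $h^{-1} = h^{\ast}$ for $h \in H$, the set of monomials is closed under $\ast$.  The columns of
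elements of $H$ are good vectors, so by Lemma \ref{lemma:substitute} every monomial is an entry of a good vector.  Lemma \ref{lemma:weighted} therefore implies that
$\cP$ contains the monomials and is closed under multiplication by them on either side.

The map $G_d \rightarrow B$ taking $g$ to $g_{12}$ has surjective derivative at the identity, and so does the map taking $g$ to $g_{21}$.  Since $H$ is Zariski dense, it follows
that the monomials span $B$ over $\Q$.  It also follows that we can fix some $h \in H$ such that $h_{11}$, $h_{12}$, and $h_{21}$ are invertible in $B$.

\begin{lemma}
\label{lemma:positive}
Every element of $B$ has a positive integer multiple that is a sum of monomials.
\end{lemma}
\begin{proof}
Let $J$ be the set of $x \in B$ such that both $x$ and $-x$ are sums of monomials.  This is an additive group that is closed under multiplication by monomials.  The first two
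columns of $h$ are orthogonal, so
\[-h_{11}^{\ast} h_{12} = \sum_{i \geq 2} h_{i1}^{\ast} h_{i2}.\]
Thus $J$ contains the invertible element $h_{11}^{\ast} h_{12}$.  Since the monomials span $B$ over $\Q$, so does $J$.
\end{proof}

\subsection{Equal weights}
We next show that the weights in Lemma \ref{lemma:weighted} can in effect be made equal.

\begin{lemma}
\label{lemma:equal}
For all $q \geq 2$, there is an invertible $F$-linear map $L_q\colon B \rightarrow B$ with $L_q(\cO) \subset \cO$ such that
\[L_q(\alpha_1 + \cdots + \alpha_q) \in \cP \quad \text{for all $\alpha_1,\ldots,\alpha_q \in \cP$}.\]
\end{lemma}
\begin{proof}
For $t \in \cO$, let $\lambda_t \in \End_{\cO_S}(\cO)$ be the map $\alpha \mapsto t^{\ast} \alpha t$.  Repeatedly substituting the first column of $h$, we get for each
$k$ a good vector with $2^k$ distinguished positions whose entries are the words of length $k$ in $h_{11}$ and $h_{21}$.  The {\em weight} of a set of distinguished positions
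will be the sum of the $\lambda_t$ over its entries $t$.  By Lemma \ref{lemma:weighted}, it is enough to find $q$ disjoint sets with the same invertible weight.

At each place in $S$, the norms of these $\lambda_t$ grow at most exponentially in $k$.  The number of elements of $\End_{\cO_S}(\cO)$ with norm at most $R$ at all places in $S$
is bounded by a polynomial in $R$.  There is thus a constant $C$ such that for each fixed $r$, the sets of size $r$ have $O(C^k)$ different weights.  Fix $r$ with $2^r > C$.  Fix
also a prime $\ell > r$ that lies below no place of $S$ such that $h_{11}$ and $h_{21}$ are invertible in the finite ring $\cO/\ell\cO$.

A fixed positive proportion of the distinguished entries are congruent to a single $t_0$ modulo $\ell$.  Use only these positions.  The number of sets of size $r$ is still at least a
positive constant times $2^{kr}$ once $k$ is big enough.  Increasing $k$, we can thus find more than $r!(q-1)^r$ of them with the same weight.  By the sunflower lemma of Erd\H{o}s--Rado \cite{ErdosRado},
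any such family contains $q$ sets whose pairwise intersections are all equal.  Deleting this common intersection, we get $q$ disjoint sets of some size $1 \leq j \leq r$ with the same weight
$L_q$.  Modulo $\ell$ we have $L_q \equiv j \lambda_{t_0}$, which is invertible.  It follows that $L_q$ is invertible over $F$.
\end{proof}

\subsection{Digit expansions}
The following is the main result of this section.  Its second step is a standard rounding argument from the theory of number systems; cf.\ \cite{AkiyamaZaimi}.

\begin{lemma}
\label{lemma:neighborhood}
The set $\cP$ is a neighborhood of $0$ in $B$ for the adelic topology.
\end{lemma}
\begin{proof}
Write $B_T = \prod_{v \in T} B_v$ and $B_D = \prod_{v \in D} B_v$, so $\cO$ is a cocompact lattice in $B_T \times B_D$.  The proof has three steps.

\begin{step}{1}
There are invertible $F$-linear maps $L,\Theta\colon B \rightarrow B$ that preserve $\cO$ and satisfy the following:
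\begin{itemize}
\item $\Theta(\alpha) + L(\alpha') \in \cP$ for all $\alpha,\alpha' \in \cP$.
\item The powers $\Theta^{-j}$ tend to $0$ on $B_T$ as $j \rightarrow \infty$.
\end{itemize}
\end{step}

Every $Z$-linear map $B \rightarrow B$ has the form $t \mapsto \sum x_i t y_i$.  Apply this to the reduced trace $\Trd\colon B \rightarrow Z$, and expand the $x_i$ and $y_i$ using Lemma
\ref{lemma:positive}.  We get a positive integer $m_0$ and monomials $x_1,y_1,\ldots,x_{q_0},y_{q_0}$ with
\begin{equation}
\label{eqn:trace}
m_0 \Trd(t) = \sum_{i=1}^{q_0} x_i t y_i \quad \text{for all $t \in B$}.
\end{equation}
Let $\nu_1,\ldots,\nu_k$ be the places of $Z$ above $T$.  Set $L = L_q$ with $q = k q_0 + 1$.  For monomials $t_1,\ldots,t_k$, the central element
\[\beta = m_0 \left(\Trd(t_1) + \cdots + \Trd(t_k)\right)\]
is by \eqref{eqn:trace} a sum of $k q_0$ monomials.  For $\alpha \in \cP$, it follows that $\beta \alpha$ is a sum of $k q_0$ elements of $\cP$.  The map $\Theta(\alpha) = L(\beta \alpha)$ thus
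has the first property.  Since $L$ does not depend on the $t_i$, for the second it is enough to make $\beta$ arbitrarily large at all the $\nu_i$ at once.

The group $H$ is unbounded at all places in $T$ and the set of monomials is closed under $\ast$, so this set is unbounded at each $\nu_i$.  It is also closed under products and spans $B$.  Since the
trace form is nondegenerate, the reduced traces of monomials are therefore unbounded at $\nu_i$.  Choose for each $i$ a sequence of monomials whose traces tend to infinity at $\nu_i$.  After passing to
subsequences, there is a constant $C$ such that at each $\nu_j$, the traces of each sequence either tend to infinity or are bounded by $C$.  Now choose $t_1,\ldots,t_k$ from these sequences in
turn.  If $t_i$ is far enough along its sequence, then adding $\Trd(t_i)$ makes the partial sum as large as we like at $\nu_i$, and decreases its absolute value at each earlier place by at most $C$.  The step
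follows.

\begin{step}{2}
There is a finite set $\Phi \subset \cO$ such that every $\alpha \in \cO$ with $\|\alpha\|_v \leq 1$ for all $v \in D$ is a finite sum $\sum_{j \geq 0} \Theta^j(\phi_j)$ with $\phi_j \in \Phi$.
\end{step}

Let $K \subset B_T \times B_D$ be a compact set with $K = -K$ that contains the product of the unit balls and satisfies $\cO + K = B_T \times B_D$.  Let $\xi_j \in B_T \times \{0\}$ be the
$B_T$-component of $\Theta^{-j}(\alpha)$.  Choose $\alpha_j \in \cO$ with $\alpha_j - \xi_j \in K$.  By our assumption on $\alpha$ we can take $\alpha_0 = \alpha$, and since $\xi_j \rightarrow 0$ we can take
$\alpha_j = 0$ for all but finitely many $j$.  Since $\Theta(\xi_{j+1}) = \xi_j$, the element $\phi_j = \alpha_j - \Theta(\alpha_{j+1})$ lies in the finite set $\Phi = \cO \cap (K + \Theta(K))$.  The sum
$\sum_j \Theta^j(\phi_j)$ telescopes to $\alpha$.

\begin{step}{3}
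We prove the lemma.
\end{step}

By Lemma \ref{lemma:positive}, there are integers $m_1 \geq 1$ and $q_1 \geq 2$ such that for all $\phi \in \Phi$, the element $m_1 L^{-1}(\phi)$ is a sum of $q_1$ elements of $\cP$.  Let
$\alpha = \sum_j \Theta^j(\phi_j)$ be as in Step 2, and write $m_1 L^{-1}(\phi_j) = \sum_{i=1}^{q_1} \pi_{ij}$ with $\pi_{ij} \in \cP$.  Then
\[m_1 \alpha = \sum_{i=1}^{q_1} \Big(\sum_j \Theta^j L(\pi_{ij})\Big).\]
Repeated use of Step 1 shows that each inner sum lies in $\cP$.  Thus $m_1 L_{q_1}(\alpha) \in \cP$.  These $\alpha$ form a neighborhood of $0$ and $m_1 L_{q_1}$ is a homeomorphism, so the lemma follows.
\end{proof}

\subsection{Several frames}
We can now prove the proposition.

\begin{proof}[Proof of Proposition \ref{proposition:gram}]
Number the columns of the frames we want by $1,\ldots,md$, in order.  As in the proof of Lemma \ref{lemma:equal}, there is a good vector $p$ with invertible entries $t_{kl} = t_{lk}$ in distinct positions, one for each
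pair $\{k,l\}$ of distinct columns.  By Lemma \ref{lemma:neighborhood}, the intersection of the sets $t_{kl}^{\ast} \cP t_{kl}$ is a neighborhood of $0$ in $B$.  Let $\cU$ be the set of matrices with entries in it.

Consider $A_{ij} \in \cU$.  For each $k<l$, choose good vectors $p_{kl}$ and $p_{lk}$ such that $t_{kl}^{\ast} p_{kl}^{\ast} p_{lk} t_{kl}$ is the required inner product of columns $k$ and $l$.  If these columns belong to the same
frame, then the required inner product is $0$ and we take $p_{kl} = e_1$ and $p_{lk} = e_2$.  To build column $k$, start with $p$ and substitute $p_{kl} t_{kl}$ for $t_{kl}$ for all $l \neq k$.  Arrange the coordinates so that for each
$k<l$, the vectors $p_{kl} t_{kl}$ and $p_{lk} t_{kl}$ occupy a common set of coordinates in their original relative position, and so that there are no other overlaps.  The columns then have the required inner products.  Those
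in the same frame have disjoint supports, so the frames are good by Lemma \ref{lemma:substitute}.
\end{proof}

\section{Moving a frame around a loop}
\label{section:loops}

We now use Proposition \ref{proposition:gram} to prove the following.

\begin{proposition}
\label{proposition:loops}
There is a congruence subgroup of $\tG_d(F)$ whose image $\Delta$ in $G_d(F)$ has the following property.  For all $g \in \Delta$, there exists $\gamma \in H[\infty]$ with $\gamma u_0 = u_0 g$.
\end{proposition}

\subsection{Elementary moves}
For a frame $x$ and $a \in G_d(F)$, define
\[r_x(a) = 1 + x(a-1)x^{\ast}.\]
If $x = \varphi u_0$ with $\varphi \in \hH$, then $r_x(a) = \varphi (a \oplus 1) \varphi^{-1}$.  Thus $r_x(a) \in H[\infty]$ whenever $x$ is good and $a \in H$.

We can fix some $a \in H$ such that $a^k - 1$ is invertible for all $k \geq 1$.  Indeed, only finitely many roots of unity are eigenvalues of $\Q$-linear maps $B^d \rightarrow B^d$, so it is enough to arrange this for a single
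suitable $k$.  That is a Zariski open condition, and it is nonempty since $d$ is even.\footnote{Over an algebraic closure, $G_d$ is a special linear, symplectic, or even special orthogonal group.  In each case the standard
representation has no zero weight.}  Set $P = (a-1)^{-1}$.  Since $a^{\ast} = a^{-1}$, we have
\begin{equation}
\label{eqn:p}
P^{\ast} = (a^{-1}-1)^{-1} \quad \text{and} \quad P + P^{\ast} = -1.
\end{equation}
For $c \in F^{\times}$ and any $d$-tuple $f$ of vectors, it follows that
\begin{equation}
\label{eqn:move}
r_x(a) f = f + cx \quad \text{if $x^{\ast} f = cP$}, \qquad r_x(a^{-1}) f = f + cx \quad \text{if $x^{\ast} f = cP^{\ast}$}.
\end{equation}

\subsection{Six moves}
Let $u$, $x$, and $y$ be frames and let $c \in F^{\times}$.  We would like to move $u$ to $u + cx + cy$ by applying $r_x(a)$ and then $r_y(a^{-1})$.  The failure of the two conditions in \eqref{eqn:move} is measured by
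\begin{equation}
\label{eqn:defects}
Q = P - c^{-1} x^{\ast} u \quad \text{and} \quad R = P^{\ast} - c^{-1} y^{\ast} u - y^{\ast} x.
\end{equation}
Set $Y = (Q+R)/2$.  Expanding and using \eqref{eqn:p}, we find that
\begin{equation}
\label{eqn:norm}
(u+cx+cy)^{\ast} (u+cx+cy) = 1 - 2c^2 (Y + Y^{\ast}).
\end{equation}
The following lemma corrects this failure by temporarily adding two more frames.

\begin{lemma}
\label{lemma:six}
With the above notation, assume that $x$ and $y$ are good and that $u+cx+cy$ is a frame.  Let $z$ and $w$ be good frames with
\begin{equation}
\label{eqn:helpers}
\begin{gathered}
z^{\ast} u = cP, \qquad w^{\ast} u = c(P+Y), \qquad z^{\ast} w = Y,\\
x^{\ast} z = Q - Y, \qquad x^{\ast} w = Y, \qquad y^{\ast} z = R, \qquad y^{\ast} w = 0.
\end{gathered}
\end{equation}
Then some element of $H[\infty]$ takes $u$ to $u+cx+cy$.
\end{lemma}
\begin{proof}
By \eqref{eqn:norm}, we have $Y + Y^{\ast} = 0$.  Using this along with \eqref{eqn:defects} and \eqref{eqn:helpers}, we calculate:
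\begin{align*}
z^{\ast} u &= cP,\\
w^{\ast}(u + cz) &= c(P + Y + Y^{\ast}) = cP,\\
x^{\ast}(u + cz + cw) &= c(P-Q) + c(Q-Y) + cY = cP,\\
y^{\ast}(u + cz + cw + cx) &= y^{\ast} u + cR + c y^{\ast} x = cP^{\ast},\\
z^{\ast}(u + cw + cx + cy) &= c(P + Y + (Q-Y)^{\ast} + R^{\ast}) = c(P + Y + Y^{\ast}) = cP,\\
w^{\ast}(u + cx + cy) &= c(P + Y + Y^{\ast}) = cP.
\end{align*}
By \eqref{eqn:move}, the first four lines say that $r_z(a)$, $r_w(a)$, $r_x(a)$, and $r_y(a^{-1})$ successively add $cz$, $cw$, $cx$, and $cy$ to $u$.  The last two say that $r_z(a)^{-1}$ and $r_w(a)^{-1}$ then remove
$cz$ and $cw$.
\end{proof}

\subsection{Closing the loop}
Lemma \ref{lemma:six} does not require $u$ to be good.  We will apply it to both $u$ and $ug$.

\begin{proof}[Proof of Proposition \ref{proposition:loops}]
Say that $g \in G_d(F)$ is {\em realized} if $\gamma u_0 = u_0 g$ for some $\gamma \in H[\infty]$.  The realized elements form a subgroup.  Since $H[\infty]$ is normal in $\hH$, in this definition we can replace $u_0$ by any good
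frame.  Let $\cU$ be the neighborhood from Proposition \ref{proposition:gram} for $m=7$.  Shrinking it, we can assume that it is the intersection of $\Mat_d(B)$ with $\prod_{v \notin T} \cU_v$, where each $\cU_v$ is open and
$\ast$-invariant and $\cU_v = \Mat_d(\cO_v)$ for almost all $v$.

\begin{step}{1}
Let $c \in F^{\times}$, let $b = a^k$ with $k \geq 1$, and let $g \in G_d(F)$.  We give a list of matrices such that $g$ is realized if they all lie in $\cU$.
\end{step}

Define
\begin{equation}
\label{eqn:e}
E = c^{-2} \left((b-1)^{-1}(g-1) - (1-c^2)\right).
\end{equation}
Our list consists of inner products between seven frames $u,x,y,z_1,w_1,z_2,w_2$:
\begin{itemize}
\item For $u$, $x$, and $y$, we require
\[x^{\ast} u = c(P + E^{\ast}), \qquad y^{\ast} u = cP^{\ast}, \qquad y^{\ast} x = -E^{\ast}.\]
\item For $z_1$ and $w_1$, we require \eqref{eqn:helpers} with
\[Q_1 = -E^{\ast}, \qquad R_1 = E^{\ast}, \qquad Y_1 = 0.\]
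These are the values of \eqref{eqn:defects} for $(u,x,y)$.
\item For $z_2$ and $w_2$, we require \eqref{eqn:helpers} with $u$ replaced by $ug$ and with
\[Q_2 = P - (P+E^{\ast})g, \qquad R_2 = P^{\ast} - P^{\ast} g + E^{\ast}, \qquad Y_2 = (Q_2+R_2)/2.\]
These are the values of \eqref{eqn:defects} for $(ug,x,y)$.  In particular, $z_2^{\ast} u = cPg^{\ast}$ and $w_2^{\ast} u = c(P+Y_2)g^{\ast}$.
\item We require $z_1$ and $w_1$ to be orthogonal to $z_2$ and $w_2$.
\end{itemize}
This specifies one inner product for each pair of frames.  Assume that all of them lie in $\cU$.  Proposition \ref{proposition:gram} then gives good frames with these inner products.

Since $Y_1 = 0$, equation \eqref{eqn:norm} says that $u+cx+cy$ is a frame.  Lemma \ref{lemma:six} thus gives $\gamma_1 \in H[\infty]$ with $\gamma_1 u = u+cx+cy$.  By \eqref{eqn:p} and \eqref{eqn:e},
\[u^{\ast}(u + cx + cy) = 1 + c^2(P^{\ast} + E + P) = (b-1)^{-1}(g-1).\]
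It follows that
\[r_u(b)(u + cx + cy) = ug + cx + cy.\]
Since $r_u(b)$ is unitary, $ug+cx+cy$ is also a frame.  A second use of Lemma \ref{lemma:six} gives $\gamma_2 \in H[\infty]$ with $\gamma_2 ug = ug+cx+cy$.  We conclude that $\gamma_2^{-1} r_u(b) \gamma_1$ takes $u$ to $ug$,
so $g$ is realized.

\begin{step}{2}
We can choose $c$ and $b$ and a nonempty open set $\Omega \subset \tG_d(\A^T)$ such that for all $g$ in the image of $\tG_d(F) \cap \Omega$, the matrices from Step 1 lie in $\cU$.
\end{step}

These matrices are polynomials with coefficients in $\Z[1/2]$ in $c$, $P$, $g$, $E$, and their adjoints.  If we set $g=1$ and $E=0$ in these polynomials, then each becomes $0$, $cP$, or $cP^{\ast}$.  Since $F$ is dense in $\A^T$, we
can choose $c \in F^{\times}$ with $cP \in \cU$.  Let $\Sigma \supset D$ be a finite set of places outside $T$ such that for $v \notin T \cup \Sigma$, the elements $2$ and $c$ are units, $P$ is integral, and
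$\cU_v = \Mat_d(\cO_v)$.  The matrices then lie in $\cU$ provided that the following hold:
\begin{itemize}
\item[(a)] For $v \in \Sigma$, the pair $(g,E)$ lies in a certain open neighborhood of $(1,0)$ at $v$.  This neighborhood does not depend on $b$.
\item[(b)] For $v \notin T \cup \Sigma$, both $g$ and $E$ are integral at $v$.
\end{itemize}
For fixed $b$, these conditions define an open set $\Omega \subset \tG_d(\A^T)$.  Indeed, each is open, and at almost all places $E$ is integral whenever $g$ is.  It remains to choose $b$ so that $\Omega \neq \emptyset$.

The element $a$ lies in a compact subgroup of $\prod_{v \in \Sigma} G_d(F_v)$.  It thus has positive even powers $b$ that are arbitrarily close to $1$ at all places in $\Sigma$.  For such a $b$ and for $v \in \Sigma$, let
$X = \log b$ and $g_v = \exp((1-c^2) X)$.  The element $g_v$ lies in $G_d(F_v)$ and lifts to $\tG_d(F_v)$.  Letting $\psi$ be the power series $(e^t-1)/t$, we have
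\[(b-1)^{-1}(g_v-1) = (1-c^2)\, \psi(X)^{-1}\, \psi((1-c^2)X).\]
As $b \rightarrow 1$, this tends to $1-c^2$ and $g_v$ tends to $1$.  By \eqref{eqn:e}, we can therefore fix $b$ such that $g_v$ satisfies (a) for all $v \in \Sigma$.  For $v \notin T \cup \Sigma$, take $g_v = b$.  This gives $E=1$,
so (b) holds.  Since $b$ is a square, it lifts to $\tG_d(F)$.  The $g_v$ thus lift to a point of $\Omega$.

\begin{step}{3}
We prove the proposition.
\end{step}

Let $\Lambda$ be the group of elements of $\tG_d(F)$ whose images are realized.  By the first two steps it contains $\tG_d(F) \cap \Omega$, which is nonempty by Theorem \ref{theorem:approximation}.  Thus $\Lambda$ is open in the adelic
topology, and hence also closed.  By Theorem \ref{theorem:approximation} again, $\Lambda$ is the intersection of $\tG_d(F)$ with an open subgroup of $\tG_d(\A^T)$, namely its closure.  An open subgroup contains the connected group
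$\prod_{v \in D} \tG_d(F_v)$ and a compact open subgroup of $\tG_d(\A^S)$.  We conclude that $\Lambda$ contains a congruence subgroup.
\end{proof}

\section{Proof of the main theorem}
\label{section:proof}

It remains to remove the action of our loops on the extra coordinates.  We do this with the commutation argument familiar from Whitehead's lemma.

\begin{proof}[Proof of Theorem \ref{maintheorem:general}]
As before, by Lemma \ref{lemma:enlarge} we can assume that $d$ is large and even and that $H$ is unbounded at all places in $T$.  Let $\Delta$ be the group from Proposition \ref{proposition:loops}.  If $\gamma \in H[\infty]$ satisfies
$\gamma u_0 = u_0 g$, then since $\gamma$ is unitary it is a block matrix $g \oplus g'$.  In particular, $\Delta < G_d(\cO)$.  The group $\Delta$ is finitely generated by Theorem \ref{theorem:kazhdan}.  There is therefore a single $r$
such that for all $g \in \Delta$, some matrix $g \oplus g'$ lies in $H[d+r]$.

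Let $N \geq 3d+r$.  Consider $g \in \Delta$ and injections $I,J\colon \{1,\ldots,d\} \rightarrow \{1,\ldots,N\}$.  Choose an injection $K\colon \{1,\ldots,r\} \rightarrow \{1,\ldots,N\}$ whose image misses those of $I$ and $J$.
Both $g_I g'_K$ and $g_J g'_K$ lie in $H[N]$, and hence so does $g_I g_J^{-1}$.  Let $M < H[N]$ be the group generated by all these elements $g_I g_J^{-1}$.  It is a subgroup of $\Delta[N]$.

We claim that $M$ is normal in $\Delta[N]$.  Let $f_{I'}$ be a generator of $\Delta[N]$, and choose an injection $J'$ whose image misses those of $I$ and $J$.  Since $f_{J'}$ commutes with $g_I g_J^{-1}$, conjugating $g_I g_J^{-1}$ by
$f_{I'}$ has the same effect as conjugating it by $f_{I'} f_{J'}^{-1} \in M$.  The claim follows.

The image of $g_I$ in $\Delta[N]/M$ does not depend on $I$.  Any two generators of this quotient can thus be represented by matrices with disjoint supports, so it is abelian.  Proposition \ref{proposition:generation} says that $\Delta[N]$ has
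finite index in $G_N(\cO)$, and then Theorem \ref{theorem:kazhdan} says that its abelianization is finite.  We conclude that $M$ has finite index in $G_N(\cO)$, and hence so does $H[N]$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AkiyamaZaimi}
S. Akiyama and T. Za\"{\i}mi, Comments on the height reducing property, Cent. Eur. J. Math. 11 (2013), 1616--1627.

\bibitem{AGR}
M. Amy, A. N. Glaudell, and N. J. Ross, Number-theoretic characterizations of some restricted Clifford+$T$ circuits, Quantum 4 (2020), 252.

\bibitem{Aoun}
R. Aoun, Random subgroups of linear groups are free, Duke Math. J. 160 (2011), 117--173.

\bibitem{BenoistMiquel}
Y. Benoist and S. Miquel, Arithmeticity of discrete subgroups containing horospherical lattices, Duke Math. J. 169 (2020), 1485--1539.

\bibitem{Borel}
A. Borel, Stable real cohomology of arithmetic groups, Ann. Sci. \'{E}cole Norm. Sup. (4) 7 (1974), 235--272.

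\bibitem{Borovoi}
M. Borovoi, Abelianization of the second nonabelian Galois cohomology, Duke Math. J. 72 (1993), 217--239.

\bibitem{BoulandAaronson}
A. Bouland and S. Aaronson, Generation of universal linear optics by any beam splitter, Phys. Rev. A 89 (2014), 062316.

\bibitem{BravThomas}
C. Brav and H. Thomas, Thin monodromy in $\Sp(4)$, Compos. Math. 150 (2014), 333--343.

\bibitem{ChildsWiebe}
A. M. Childs and N. Wiebe, Hamiltonian simulation using linear combinations of unitary operations, Quantum Inf. Comput. 12 (2012), 901--924.

\bibitem{Ebeling}
W. Ebeling, An arithmetic characterisation of the symmetric monodromy groups of singularities, Invent. Math. 77 (1984), 85--99.

\bibitem{ErdosRado}
P. Erd\H{o}s and R. Rado, Intersection theorems for systems of sets, J. London Math. Soc. 35 (1960), 85--90.

\bibitem{FuchsRivin}
E. Fuchs and I. Rivin, Generic thinness in finitely generated subgroups of $\SL_n(\Z)$, Int. Math. Res. Not. IMRN 2017, 5385--5414.

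\bibitem{GilesSelinger}
B. Giles and P. Selinger, Exact synthesis of multiqubit Clifford+$T$ circuits, Phys. Rev. A 87 (2013), 032332.

\bibitem{Janssen}
W. A. M. Janssen, Skew-symmetric vanishing lattices and their monodromy groups, Math. Ann. 266 (1983), 115--133.

\bibitem{Kneser}
M. Kneser, Normalteiler ganzzahliger Spingruppen, J. Reine Angew. Math. 311/312 (1979), 191--214.

\bibitem{KMRT}
M.-A. Knus, A. Merkurjev, M. Rost, and J.-P. Tignol, {\it The book of involutions}, American Mathematical Society, 1998.

\bibitem{KLLR}
A. Kontorovich, D. D. Long, A. Lubotzky, and A. W. Reid, What is \ldots\ a thin group?, Notices Amer. Math. Soc. 66 (2019), 905--910.

\bibitem{Margulis}
G. A. Margulis, {\it Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{Oh}
H. Oh, Discrete subgroups generated by lattices in opposite horospherical subgroups, J. Algebra 203 (1998), 621--676.

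\bibitem{PR}
V. Platonov and A. Rapinchuk, {\it Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{Sarnak}
P. Sarnak, Notes on thin matrix groups, in {\it Thin groups and superstrong approximation}, 343--362, Math. Sci. Res. Inst. Publ. 61, Cambridge Univ. Press, 2014.

\bibitem{Scharlau}
W. Scharlau, {\it Quadratic and Hermitian forms}, Springer, 1985.

\bibitem{Swierczkowski}
S. \'{S}wierczkowski, A class of free rotation groups, Indag. Math. (N.S.) 5 (1994), 221--226.

\bibitem{Tits}
J. Tits, Syst\`{e}mes g\'{e}n\'{e}rateurs de groupes de congruence, C. R. Acad. Sci. Paris S\'{e}r. A 283 (1976), 693--695.

\bibitem{VenkataramanaDense}
T. N. Venkataramana, On Zariski dense subgroups of arithmetic groups, J. Algebra 108 (1987), 325--339.

\bibitem{VenkataramanaBurau}
T. N. Venkataramana, Image of the Burau representation at $d$-th roots of unity, Ann. of Math. (2) 179 (2014), 1041--1083.

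\end{thebibliography}

\end{document}
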